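\documentclass[a4paper,11pt,oneside]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\thechapter}{\Roman{chapter}}
\numberwithin{equation}{chapter}
\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
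\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\Ve}{\mathsf{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\St}{\mathrm{St}}

\begin{document}
\title{Torsion classes and the local cohomology of cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Scholze's theorem attaching Galois determinants to the mod $p^m$ cohomology of the locally symmetric spaces of $\GL_n$ over a totally real or CM field. It covers every prime, level and weight, with a uniform bound on the nilpotent ideal. It uses no perfectoid spaces and no completed cohomology.

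A computation with Fourier series embeds the compactly supported cohomology for $\GL_n$ into the local cohomology of the sheaf of cusp forms at the zero-dimensional cusps of a symplectic or unitary Shimura variety. Generalized Hasse invariants, which we construct from a maximum principle on a finite set, then give congruences to classical cusp forms of the same level.
\end{abstract}

\maketitle
\tableofcontents

\chapter{Introduction}
\renewcommand{\thesection}{\thechapter}

Let $F$ be a number field and $p$ a prime. For a compact open subgroup $K\subset\GL_n(\A_{F,f})$, put
\[
X_K=\GL_n(F)\backslash\bigl[\GL_n(F\otimes\R)/\R_{>0}K_\infty\times\GL_n(\A_{F,f})/K\bigr],
\]
where $K_\infty$ is maximal compact. The torsion in the cohomology of $X_K$ is invisible to automorphic forms on $\GL_n$. Langlands reciprocity is nevertheless expected to extend to it.

\begin{conj}[cf. Ash, \cite{Ash}]\label{ConjAsh}
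Each Hecke eigensystem in $H^i(X_K,\overline\F_p)$ comes from an $n$-dimensional representation of $\Gal(\overline F/F)$ over $\overline\F_p$.
\end{conj}

Scholze proved this for totally real and CM fields, in the following stronger form.

\begin{thm}[\cite{Scholze}]\label{IntroMain}
Let $F$ be totally real or CM, and let $A$ be the ring generated by the unramified Hecke operators on $H^i(X_K,\Z/p^m)$. There are an ideal $I\subset A$ with $I^N=0$, where $N$ depends only on $n$ and $[F:\Q]$, and a continuous $n$-dimensional Galois determinant over $A/I$ whose Frobenius polynomials are the Hecke polynomials.
\end{thm}

Our purpose is to give a simpler proof. The precise statement, which allows coefficient systems, is Theorem \ref{MainThm} below; it is \cite[Theorem V.4.1]{Scholze}.

As in \cite{HLTT} and \cite{Scholze}, which follow a suggestion of Clozel, we regard $\GL_n$ as the Siegel Levi subgroup of a symplectic or unitary group $G$. We fix one level for $G$ and stay there. Let $\X$ be the integral model of the minimal compactification obtained by normalizing the Siegel one, let $\omega$ be its ample Hodge bundle, and let $\II$ be the ideal of the boundary. Let $C$ be the set of closed points of $\X$ given by the zero-dimensional cusps that correspond to the components of $X_K$. The first ingredient is the following result (Theorem \ref{Injection}).

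\begin{thm}\label{IntroInj}
If $K$ is a sufficiently small principal congruence subgroup, there is a Hecke-equivariant injection
\[
H^j_c(X_K,\Z/p^m)\hookrightarrow H^{j+1}_C(\X,\II/p^m).
\]
\end{thm}

For the modular curve, the local cohomology of the ideal $qR[[q]]$ is $R((q))/qR[[q]]$, and the theorem says that this contains the constants. The general proof is similar. It rests on the fact that constant terms still make sense after some monomials $q^T$ have been inverted.

By duality, finitely many local cohomology classes remain nonzero in the global cohomology of $\II\otimes\omega^{-k}/p^m$ for suitable large $k$. The second ingredient treats these global groups (Propositions \ref{Devissage} and \ref{ChainOnX}).

\begin{thm}\label{IntroCong}
For all $j$ and all $k\in\Z$, the Hecke action on $H^j(\X,\II\otimes\omega^k/p^m)$ is congruent, up to bounded nilpotence, to the action on classical cusp forms of large weight.
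\end{thm}

This follows from Serre vanishing and a chain of generalized Hasse invariants. The argument asks nothing of the singularities of $\X$. For that reason ramification of $p$ in $F$ and deep level at $p$ cost nothing. Cusp forms on $G$ have Galois representations, and a twisting argument extracts the $n$-dimensional factor.

These steps replace the perfectoid Shimura variety, the Hodge--Tate period map and the torsion comparison theorem of \cite{Scholze}. Theorem \ref{IntroInj} captures all of $H^*_c$, and not only interior cohomology, so the induction over the boundary of $X_K$ disappears as well. Our constant $N$ is much larger than Scholze's, and we do not recover his results on the geometry and completed cohomology of Shimura varieties.

\medskip
\noindent{\bf Earlier work.}
The complete proofs of Theorem \ref{IntroMain} known to us all use perfectoid Shimura varieties; see \cite{NT} for a refinement and \cite{CS} for a survey. The closest work to ours is Boxer's thesis. In \cite[\S1.3]{Boxer} he announces a proof of cases of Scholze's theorem by means of boundary classes in coherent cohomology, modifying \cite{HLTT}. The idea of taking this route is therefore his. We have not found a written account of that proof, and the congruences in the thesis concern good reduction. That the cohomology of arithmetic groups contributes to coherent cohomology at the boundary is classical over $\C$; see \cite{Freitag} and \cite{HZ}.

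Generalized Hasse invariants are due to Boxer, \cite{Boxer}, and Goldring--Koskivirta, \cite{GK}. Like Boxer's, our construction starts from Oort's canonical filtration and the generalized Raynaud trick, \cite{Oort}. The use of such invariants to move classes into degree zero goes back to \cite{Serre} and \cite{ERX}, and is developed in \cite{Boxer} and \cite{GK}. The twisting argument is a shortened form of \cite[Section V.3]{Scholze}, itself based on \cite{HLTT}.

What we add is the following. We prove Theorem \ref{IntroInj}. We obtain the extension of the Hasse invariants from a maximum principle (Lemma \ref{MaxPrinciple}), with no computation of orders of vanishing. We arrange the d\'evissage so that it needs no regular sequences. Finally, we factor the determinant by setting a twisting variable equal to zero.

\medskip
\noindent{\bf Results assumed.}
Apart from standard foundations, two results are quoted. Theorem \ref{CharZero} gives Galois representations for holomorphic cusp forms on $G$. It is the same automorphic input as in \cite{Scholze}, with the same dependence on endoscopy. Theorem \ref{Models} describes the completed local rings of $\X$ at the zero-dimensional cusps. It is the PEL analogue, due to Lan and Madapusi Pera, of a result of Faltings--Chai, and it is not used in \cite{Scholze}. Neither result concerns torsion classes or higher cohomology.

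Chapter \ref{Prelim} contains the general lemmas. Chapter \ref{HasseChapter} constructs the Hasse invariants. Chapter \ref{CuspChapter} proves Theorems \ref{IntroInj} and \ref{IntroCong}, and Chapter \ref{GaloisChapter} deduces the main theorem.

\renewcommand{\thesection}{\thechapter.\arabic{section}}

\chapter{Preliminaries}\label{Prelim}

In this chapter $\OO$ is a complete discrete valuation ring of characteristic $0$ with residue field $\overline\F_p$, and $\X$ is any projective $\OO$-scheme with an ample line bundle $\omega$. We write $\FF(k)=\FF\otimes\omega^k$.

\section{Hecke sheaves}\label{HeckeSection}

Fix a finite set $\Sigma$. For each $\eta\in\Sigma$, suppose given finite maps $p_1,p_2:\X_\eta\to\X$ and an isomorphism $p_1^*\omega\cong p_2^*\omega$. Let $\HH_\Sigma$ be the free associative $\Z_p$-algebra on symbols $T_\eta$.

\begin{definition}
A Hecke sheaf is a quasi-coherent sheaf $\FF$ on $\X$ together with $\OO_\X$-linear maps $u_\eta:p_{1*}p_2^*\FF\to\FF$ for $\eta\in\Sigma$.
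\end{definition}

No relations are imposed. As $p_{1*}p_2^*$ is right exact, kernels and cokernels of morphisms of Hecke sheaves are Hecke sheaves. So is $\FF(k)$, by the projection formula.

Call a closed subset $Z\subset\X$ \emph{stable} if $p_1^{-1}Z=p_2^{-1}Z$ for all $\eta$. For such $Z$ and a bounded below complex $\FF$ of Hecke sheaves, let $T_\eta$ act by
\[
H^j_Z(\X,\FF)\to H^j_{p_2^{-1}Z}(\X_\eta,p_2^*\FF)=H^j_Z(\X,p_{1*}p_2^*\FF)\xrightarrow{u_\eta}H^j_Z(\X,\FF),
\]
where $p_2^*$ is applied term by term. This action of $\HH_\Sigma$ is natural in $Z$ and $\FF$, and commutes with shifts. Connecting homomorphisms are induced by maps out of a mapping cone, so long exact sequences are $\HH_\Sigma$-linear.

Let $Z$ be a stable reduced closed subscheme of the special fibre. A section $s$ of a power of $\omega|_Z$ is \emph{invariant} if $p_1^*s$ and $p_2^*s$ agree at all closed points, for all $\eta$.

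\begin{lem}\label{Lift}
Let $s$ be invariant, and let $Y\subset\X$ be a closed subscheme with support $Z$. Some positive power of $s$ lifts to a section $t\in H^0(Y,\omega^a)$ such that $t:\FF\to\FF(a)$ is a morphism of Hecke sheaves whenever the Hecke sheaf $\FF$ is an $\OO_Y$-module.
\end{lem}

\begin{proof}
In a ring where $p$ is nilpotent, two elements with nilpotent difference have equal $p^b$-th powers for large $b$. Hence the $p^b$-th powers of local lifts of $s$ glue to a section $t$ on $Y$. After increasing $b$, we also have $p_1^*t=p_2^*t$ on each of the finitely many schemes $Y_\eta=p_1^{-1}Y\cap p_2^{-1}Y$. This suffices, because $u_\eta$ factors through $p_{1*}(p_2^*\FF|_{Y_\eta})$.
\end{proof}

\begin{definition}
A Hasse chain of length $r$ consists of stable reduced closed subschemes $Z_0\supset\dots\supset Z_r=\emptyset$, with $Z_0$ the reduced special fibre, and invariant sections $s_i$ of positive powers of $\omega|_{Z_i}$ with zero set $Z_{i+1}$.
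\end{definition}

Fix a coherent Hecke sheaf $\II$ and an integer $n\geq0$. For $b>n$ define the decreasing two-sided ideals
\begin{equation}\label{Ideals}
\fa_{\Sigma,b}=p^b\HH_\Sigma+\Ann\Bigl(\bigoplus_{n<k\leq b}H^0(\X,\II(k))\Bigr)\subset\HH_\Sigma.
\end{equation}

\begin{prop}\label{Devissage}
Suppose there is a Hasse chain of length $r$. For all $j,m\geq0$ and $k\in\Z$, the module $H^j(\X,\II(k)/p^m)$ is killed by $\fa_{\Sigma,b}^{2^r-1}$ for large $b$.
\end{prop}

\begin{proof}
Let $\FF=\FF_1/\FF_2$, where $\FF_2\subset\FF_1$ are coherent Hecke subsheaves of some $\II(k)$, and suppose $\FF$ is supported on $Z_i$. We show by descending induction on $i$ that $\fa_{\Sigma,b}^{2^{r-i}-1}$ kills $H^*(\X,\FF)$ for large $b$. The case $i=r$ is trivial, and the case $i=0$ gives the proposition.

Lemma \ref{Lift} turns $s_i$ into a morphism $t:\FF\to\FF(a)$. Replace $t$ by a high power. By Serre vanishing, $\FF(a)$ then has no higher cohomology, and $H^0(\FF(a))$ is a subquotient of $H^0(\II(k+a))$, with $k+a>n$. It is killed by a power of $p$, so $\fa_{\Sigma,b}$ kills it for large $b$.

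The kernel and cokernel of $t$ are subquotients of $\II(k)$ and $\II(k+a)$ supported on $Z_{i+1}$, so the induction hypothesis applies to them. The exact sequences
\begin{gather*}
H^j(\ker t)\to H^j(\FF)\to H^j(\im t),\\
H^{j-1}(\coker t)\to H^j(\im t)\to H^j(\FF(a))
\end{gather*}
give the exponent $2(2^{r-i-1}-1)+1=2^{r-i}-1$.
\end{proof}

\section{From local to global cohomology}

\begin{lem}\label{LocalGlobal}
Let $\Lambda=\OO/p^m$, let $\FF$ be a coherent sheaf on $\X_\Lambda$, and let $C$ be a finite set of closed points. Let $t\in H^0(\X_\Lambda,\omega^a)$, with $a>0$, be invertible along $C$. Then any given submodule of finite length of $H^j_C(\X,\FF)$ is mapped injectively by
\[
\rho_b:H^j_C(\X,\FF)\xrightarrow{t^{-b}}H^j_C(\X,\FF(-ab))\to H^j(\X,\FF(-ab))
\]
for large $b$.
\end{lem}

\begin{proof}
The kernels decrease, as $\rho_b=t\rho_{b+1}$. It is enough to show that each $\xi\neq0$ has $\rho_b(\xi)\neq0$ for some $b$. After raising $t$ to a power and pushing forward, we may assume that $\X_\Lambda=\mathbb P^d_\Lambda$ and that $t$ is a section of $\omega^a=\omega=\OO(1)$.

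Let $\Omega$ be the canonical bundle and $\mathcal E=\mathcal Ext^{d-j}(\FF,\Omega)$. The local rings of $\mathbb P^d_\Lambda$ are Gorenstein, so local duality, \cite[V.6]{RD}, gives $H^j_x(\FF)=\Hom(\mathcal E_x,H^d_x(\Omega))$. The residue map $H^d_x(\Omega)\to H^d(\mathbb P^d_\Lambda,\Omega)=\Lambda$ is nonzero on the socle, which is simple. Hence there is $\alpha\in\bigoplus_{x\in C}\mathcal E_x$ such that $\alpha\cdot\xi$ has nonzero total residue.

This residue depends only on the restriction of $\alpha$ to a fixed infinitesimal neighbourhood of $C$. For large $b$, we may therefore take $\alpha=t^{-b}\beta$ with
\[
\beta\in H^0(\mathcal E(b))=\Ext^{d-j}(\FF(-b),\Omega).
\]
The residue is then $\beta\cdot\rho_b(\xi)$, so $\rho_b(\xi)\neq0$.
\end{proof}

\section{Determinants}\label{DetSection}

A $d$-dimensional determinant of a group or monoid $\Delta$ over a commutative ring $A$ is a multiplicative polynomial law $D:A[\Delta]\to A$, homogeneous of degree $d$; see \cite{Chenevier}. We call $D(1-X\sigma)$ the characteristic polynomial of $\sigma$. The determinant is continuous if this polynomial is continuous in $\sigma$.

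By Amitsur's formula, \cite[Lemma 1.12, Corollary 1.14]{Chenevier}, the coefficients of $D(\sum t_i\sigma_i)$ are universal integral polynomials in the coefficients of the characteristic polynomials of words in the $\sigma_i$. We use two consequences. A determinant descends to any subring containing the coefficients of all its characteristic polynomials. It also descends to any quotient monoid through which its characteristic polynomials factor.

\chapter{Hasse invariants on the Siegel space}\label{HasseChapter}

\section{Introduction}

Fix $g\geq1$ and an odd prime $\ell\neq p$. Let $\mathcal A^*$ be the minimal compactification, over $\OO$, of the moduli space of principally polarized abelian varieties of dimension $g$ with full level $\ell$. It is normal and projective, with an ample line bundle $\omega$. There is a toroidal compactification $\overline{\mathcal A}$ carrying a semi-abelian scheme $\mathcal G$ that extends the universal family. It has a proper surjection $\pi:\overline{\mathcal A}\to\mathcal A^*$ with geometrically connected fibres, and $\pi^*\omega=\det(\Lie\mathcal G)^{-1}$. For all this see \cite[IV.6.7, V.2.5]{FC}.

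\begin{thm}\label{HasseThm}
There are reduced closed subschemes $Z_0\supset\dots\supset Z_r=\emptyset$ of $\mathcal A^*$, with $Z_0$ the reduced special fibre and $r$ depending only on $g$, and sections $s_i$ of positive powers of $\omega|_{Z_i}$ with zero set $Z_{i+1}$. They have the following properties, for $y,y'\in\overline{\mathcal A}(\overline\F_p)$.
\begin{enumerate}
\item[(i)] Suppose given an isomorphism between the formal groups of $\mathcal G_y$ and $\mathcal G_{y'}$. Then $\pi(y)\in Z_i$ if and only if $\pi(y')\in Z_i$, and in that case the isomorphism matches the values of $s_i$.
\item[(ii)] If $\mathcal G_y$ is a torus, then $s_0(\pi(y))\neq0$.
\end{enumerate}
\end{thm}

This is essentially known, by \cite{Boxer} and \cite{GK}. We give a short independent proof. We attach a nonzero vector in a power of $\omega$ to every geometric point, and determine how it specializes.

\section{The canonical flag}

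Let $H$ be a $p$-divisible group of height $2g$ and dimension $g$ over a field or discrete valuation ring of characteristic $p$, and put $\omega_H=\det(\Lie H)^{-1}$. Evaluating the Dieudonn\'e crystal of the dual of $H$ on the base gives a free module $\D$ of rank $2g$, with maps $\Fr:\D^{(p)}\to\D$ and $\Ve:\D\to\D^{(p)}$. The kernel of each is the image of the other and is a direct summand, and $\im\Fr\cong(\Lie H)^{(p)}$. All of this commutes with base change; see \cite[3.3, 4.3]{BBM}.

For a direct summand $W\subset\D$, abbreviate $\Fr(W^{(p)})$ to $\Fr W$ and $\Ve^{-1}(W^{(p)})$ to $\Ve^{-1}W$. Then $\det\Fr\D=\omega_H^{-p}$, and there is an exact sequence
\begin{equation}\label{FourTerm}
0\to\Fr\D\to\Ve^{-1}W\xrightarrow{\Ve}W^{(p)}\xrightarrow{\Fr}\Fr W\to0.
\end{equation}

Suppose the base is an algebraically closed field. Let $\WW$ be the set of subspaces obtained from $0$ and $\D$ by repeatedly applying $\Fr$ and $\Ve^{-1}$. Both operations preserve inclusions, and $\Fr W\subset\Fr\D\subset\Ve^{-1}W'$ for all $W,W'$. By induction, $\WW$ is totally ordered. It thus has at most $2g+1$ members, and each is reached in at most $2g$ operations.

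List once and for all the formal expressions $W_1,\dots,W_a$ involving at most $2g$ operations, with shorter expressions first. Define the \emph{type} of $H$ as
\[
\tau(H)=(\dim\Fr W_1,\dots,\dim\Fr W_a),
\]
and order types lexicographically. Their number is bounded in terms of $g$. The first entry that depends on $H$ is $\dim\Fr\Fr\D$, which takes its largest value $g$ exactly when $H$ is ordinary. So the ordinary type is the largest.

For a function $\delta:\WW\to\R$ with $\delta(0)=0$, put
\[
E_\delta(W)=\delta(\Fr W)+\delta(\Ve^{-1}W)-p\,\delta(W)-\delta(\Fr\D).
\]

\begin{lem}\label{MaxPrinciple}
If $E_\delta\geq0$ and $E_\delta(\D)=0$, then either $\delta=0$ or $\delta(\Fr\D)<0$.
\end{lem}

\begin{proof}
We have $\delta(\D)=0$, because $E_\delta(\D)=(1-p)\delta(\D)$. Suppose $\delta(\Fr\D)\geq0$, and let $\mu\geq0$ be the maximum of $\delta$. If $\delta(W)=\mu$, then
\[
\delta(\Fr W)+\delta(\Ve^{-1}W)\geq p\mu\geq2\mu.
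\]
So the set where $\delta=\mu$ is stable under both operations.

The sequence $W,\Fr W,\Fr\Fr W,\dots$ is monotone, so this set contains some $W$ with $\Fr W=W$. For it, \eqref{FourTerm} gives $\Ve^{-1}W=\Fr\D$, whence $0\leq E_\delta(W)=(1-p)\mu$. Thus $\mu=0$. The set where $\delta=\mu$ now contains $0$ and $\D$, so it is all of $\WW$.
\end{proof}

The sequence \eqref{FourTerm} gives isomorphisms
\[
\theta_W:(\det W)^p\otimes\det\Fr\D\cong\det\Fr W\otimes\det\Ve^{-1}W.
\]
Call a family of bases $b_W\in\det W$, for $W\in\WW$, \emph{normalized} if $b_0=1$ and
\[
\theta_W(b_W^p\otimes b_{\Fr\D})=\pm\, b_{\Fr W}\otimes b_{\Ve^{-1}W}\quad\text{for all }W.
\]
For $W=0$ this is automatic. Rescaling the bases changes the other equations through an endomorphism of the torus $\mathbb G_m^{\WW\setminus\{0\}}$, given on cocharacters by $\delta\mapsto E_\delta$. Lemma \ref{MaxPrinciple}, applied to $\pm\delta$, shows that $E_\delta=0$ forces $\delta=0$. So this endomorphism is an isogeny.

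It follows that normalized families exist, and are unique up to roots of unity of order dividing twice the degree. Only finitely many isogenies occur for given $p$ and $g$. Let $w$ be twice a common multiple of their degrees, and put
\[
\Ha(H)=b_{\Fr\D}^{-w}\in\omega_H^{pw}.
\]
This nonzero vector is compatible with isomorphisms of $p$-divisible groups and with homomorphisms of algebraically closed fields.

\begin{prop}\label{Specialize}
Let $H$ be defined over $k[[t]]$, with $k$ algebraically closed. Let $H_1$ be its geometric generic fibre and $H_0$ its special fibre. Then $\Ha(H_1)$ is integral, and one of the following holds.
\begin{enumerate}
\item[(i)] $\tau(H_0)=\tau(H_1)$, and $\Ha(H_1)$ reduces to $\Ha(H_0)$.
\item[(ii)] $\tau(H_0)<\tau(H_1)$, and $\Ha(H_1)$ reduces to $0$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend scalars to the valuation ring of an algebraic closure of $k((t))$. For $W$ in the flag of $H_1$, let $W^\circ$ be its intersection with the integral Dieudonn\'e module. This is a direct summand; let $\overline W$ be its reduction. Choose a normalized family, and let $\delta(W)$ be the valuation of $b_W$ relative to the lattice $\det W^\circ$.

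We have $\Ve^{-1}(W^\circ)=(\Ve^{-1}W)^\circ$ and $\Fr(W^\circ)\subset(\Fr W)^\circ$. By \eqref{FourTerm} for $W^\circ$, the number $E_\delta(W)$ is the valuation of the determinant of this last inclusion. Thus $E_\delta(W)\geq0$, with equality if and only if $\dim\Fr\overline W=\dim\Fr W$. Equality holds for $W=\D$. Whenever it holds, $\Fr W$ and $\Ve^{-1}W$ reduce to $\Fr\overline W$ and $\Ve^{-1}\overline W$, by counting dimensions.

If $E_\delta=0$, then $\delta=0$. The flag and the normalized family reduce to a flag and a normalized family for $H_0$, and (i) holds.

Otherwise $\delta(\Fr\D)<0$ by Lemma \ref{MaxPrinciple}, so $\Ha(H_1)$ has positive valuation. Let $i$ be minimal with $E_\delta(W_i)>0$. Each expression is $0$, is $\D$, or arises in one step from an earlier one. Hence $W_1,\dots,W_i$ reduce to the corresponding subspaces for $H_0$. The types therefore agree before the $i$-th entry, and that entry drops. This is (ii).
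\end{proof}

\section{Conclusion}

Let $\mathcal G$ be a semi-abelian variety of dimension $g$ over an algebraically closed field of characteristic $p$. Let $H(\mathcal G)$ be the product of its connected $p$-divisible group with enough copies of $\Q_p/\Z_p$ to reach height $2g$. Define $\tau(\mathcal G)$ and $\Ha(\mathcal G)$ using $H(\mathcal G)$. They depend only on the formal group.

Proposition \ref{Specialize} also holds for a semi-abelian scheme $\mathcal G$ over $k[[t]]$. Indeed, the identity components of the finite parts of the $\mathcal G[p^j]$ form a $p$-divisible group, which is open and closed in $\mathcal G[p^\infty]$. Its product with a constant group of the right height has geometric fibres $H(\mathcal G_1)$ and $H(\mathcal G_0)$.

\begin{lem}\label{Descent}
Let $f:Y\to Z$ be a proper surjection of reduced schemes of finite type over $\overline\F_p$, and $\mathcal L$ a line bundle on $Z$. Suppose the value of $s\in H^0(Y,f^*\mathcal L)$ at a geometric point depends only on the image of that point in $Z$. Then $s^{p^b}$ descends to $Z$ for large $b$.
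\end{lem}

\begin{proof}
We may assume that $Z=\Spec R$ and that $\mathcal L$ is trivial. The ring $R[s]\subset H^0(Y,\OO_Y)$ is finite over $R$, and $Y$ surjects onto its spectrum. By hypothesis, $\Spec R[s]\to Z$ is bijective on geometric points. So it is a universal homeomorphism, and induces an isomorphism on perfections, \cite[Lemma 3.8]{BhattScholze}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HasseThm}]
Let $\tau_0>\tau_1>\dots>\tau_{r-1}$ be the possible types. Let $Y_i$ be the set of points of $\overline{\mathcal A}\otimes\overline\F_p$ of type at most $\tau_i$, and $Y_r=\emptyset$. Suppose inductively that $Y_i=\pi^{-1}(Z_i)$ with $Z_i$ closed, and give both their reduced structures. For a geometric point $y$ of $Y_i$, put
\[
s(y)=\begin{cases}\Ha(\mathcal G_y)&\text{if }\tau(\mathcal G_y)=\tau_i,\\ 0&\text{otherwise.}\end{cases}
\]
By Proposition \ref{Specialize}, these values are integral and compatible with specialization along every discrete valuation ring mapping to $Y_i$.

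Let $\widetilde Y$ be the normalization of $Y_i$. At its generic points $s$ is Galois invariant, so some $s^{p^b}$ defines a rational section on $\widetilde Y$. This is regular in codimension one, hence regular. Its value at any point $y$ is $s(y)^{p^b}$, because every nongeneric local ring of $\widetilde Y$ is dominated by a discrete valuation ring of its fraction field.

By Lemma \ref{Descent}, a further power descends to $Y_i$. It is constant on the geometric fibres of $\pi$, which are proper and connected. By the lemma again, a power descends to a section $s_i$ on $Z_i$. Let $Z_{i+1}$ be its zero set. Then $\pi^{-1}(Z_{i+1})=Y_{i+1}$, and the induction continues.

Properties (i) and (ii) follow from the formula for $s(y)$, since a torus has the ordinary type $\tau_0$. Appending empty sets makes $r$ depend only on $g$.
\end{proof}

\chapter{Cusp forms modulo $p^m$}\label{CuspChapter}

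From now on $F$ is totally real or CM, with complex conjugation $c$ and fixed field $F^+$. Fix an isomorphism $\C\cong\C_p$. Let $S$ be a finite set of finite places of $F$, stable under $c$, containing the places above $p$ and those ramified over $F^+$. In this chapter and in Section \ref{Recollections} we also assume that $S$ contains all places above some odd prime $\ell\neq p$. A subscript or superscript $S$ denotes the part of a finite adelic group at $S$ or away from $S$.

\section{Integral models and Fourier expansions}

Let $G/\Q$ be the isometry group of the form
\[
\langle x,y\rangle={}^tx^c\begin{pmatrix}0&1_n\\-1_n&0\end{pmatrix}y
\]
on $F^{2n}$. It is a restriction of scalars of $\mathrm{Sp}_{2n}$ or of $U(n,n)$. The Siegel parabolic is $P=MU$, where $M=\Res_{F/\Q}\GL_n$ is given by the upper left block, and $U(\Q)$ is the space $\Her$ of matrices $T={}^tT^c$.

Identify $\Her$ with its dual by $(T,y)=\tr_{F^+/\Q}\tr(Ty)$. The action of $M(\Q)$ on the dual variable $T$ is the usual action on hermitian forms on $F^n$. We write $T\geq0$ and $T>0$ for total semidefiniteness and definiteness, and $T|_W$ for the restriction to a subspace $W\subset F^n$.

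The lattice $L=\OO_F^n\oplus(\mathfrak d_F^{-1})^n$ is self-dual for the symplectic form $\tr_{F/\Q}\langle\ ,\ \rangle$, where $\mathfrak d_F$ is the different. Let $\mathfrak n\subset\OO_{F^+}$ be an ideal divisible by $p\ell$ and supported below $S$. Let $\KK\subset G(\A_f)$ be the subgroup preserving $L\otimes\widehat\Z$ and acting trivially on $L/\mathfrak nL$. It is neat, pro-$p$ at $p$, and hyperspecial outside $S$. Moreover $\KK\cap P=(\KK\cap M)(\KK\cap U)$, and
\[
K=K(\mathfrak n):=\KK\cap M(\A_f)
\]
is the principal congruence subgroup of level $\mathfrak n$.

Let $\T_G=\Z_p[G^S/\!/\KK^S]$ and $\T_M=\Z_p[M^S/\!/K^S]$. By the Iwasawa decomposition, $U^S\backslash G^S/\KK^S=M^S/K^S$. The action of $\T_G$ on functions on this set is through the unnormalized Satake transform $\mathcal S:\T_G\to\T_M$.

Let $\KK'\subset\KK$ run through the finite intersections of $G^S$-conjugates of $\KK$. With $\mathcal D=\{z\in\Her\otimes\C:\operatorname{Im}z>0\}$, put
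\[
Y_{\KK'}=G(\Q)\backslash[\mathcal D\times G(\A_f)/\KK'].
\]
This is a union of components of the PEL Shimura variety for the group of rational similitudes. Take $\OO=W(\overline\F_p)[\mu_{p^b}]\subset\C_p$ with $b$ large in terms of $\mathfrak n$. Each $Y_{\KK'}$ then has a canonical model over $\OO[1/p]$, finite over the Siegel moduli space of genus $g=n[F:\Q]$ and level $\ell$. Let $\X_{\KK'}$ be the normalization of $\mathcal A^*$ in $Y_{\KK'}$, and let $\omega$ be the pullback of the ample bundle.

Every $x\in G(\A_f)$ defines a zero-dimensional cusp. A function near this cusp has an expansion
\[
f(z,x)=\sum_{T\in L_x,\ T\geq0}a(T,x)q^T,\qquad q^T=e^{2\pi i(T,z)},
\]
where $L_x$ is the lattice dual to $U(\Q)\cap x\KK'x^{-1}$. We use only the cusps with $x\in G':=M_S\times G^S$.

Let $\psi$ be the character of $\A_f$ with $\psi(t)=e^{-2\pi it}$ for $t\in\Q$. Define $\B_{\KK'}$ as the ring of families of formal series of the above shape, indexed by $x\in G'$, with coefficients in $\OO$, such that
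\[
a(T,ux\kappa)=\psi((T,u))\,a(T,x)\qquad(u\in U^S,\ \kappa\in\KK'\cap G').
\]
The roots of unity here have order prime to $p$, so they lie in $\OO$. The group $M(\Q)$ acts by $(\gamma a)(T,x)=a(\gamma^{-1}T,\gamma^{-1}x)$. This commutes with right translation by $G^S$.

\begin{thm}[Lan, Madapusi Pera]\label{Models}\leavevmode
\begin{enumerate}
\item[(i)] The generic fibre of $\X_{\KK'}$ is the minimal compactification of $Y_{\KK'}$. The right translations by $G^S$ between the $Y_{\KK'}$ extend to finite maps between the $\X_{\KK'}$. The accompanying isomorphisms of $\omega$, induced by prime-to-$p$ quasi-isogenies, extend as well.
\item[(ii)] Let $C_{\KK'}\subset\X_{\KK'}$ be the finite set of specializations of the cusps with $x\in G'$. Fourier expansion induces an isomorphism
\[
\widehat\OO_{\X_{\KK'},C_{\KK'}}\cong\B_{\KK'}^{M(\Q)}.
\]
It identifies the completed ideal of the boundary with the series supported on $T>0$.
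\end{enumerate}
\end{thm}

\begin{proof}[References]
See \cite[Theorem 4.1.5 and \S5.2]{MP}, or \cite[\S\S6, 10, 12, 13]{Lan} together with \cite{LanComp}. Both allow any ramification and any level at $p$. The prototype is \cite[V.2.7]{FC}. They work over $\Z_{(p)}$, and we have extended scalars to $\OO$ and normalized.

We recall how (ii) is read off from the boundary charts. Distinct cusps extend to disjoint sections. Let $\Gamma$ be the image of $P(\Q)\cap x\KK'x^{-1}$ in $M(\Q)$. The completion of a toroidal compactification along the preimage of the cusp $x$ is the quotient by $\Gamma$ of a completed torus embedding of $\Spec\OO[L_x]$. Its fan covers the cone spanned by the semidefinite elements of $\Her$. This description respects the boundary, and agrees over $\C$ with the analytic one.

By normality and the theorem on formal functions, the completed local ring consists of the $\Gamma$-invariant functions on this torus embedding. The monomial $q^T$ is regular on all charts exactly when $T\geq0$, and vanishes on the whole boundary exactly when $T>0$. Taking the product over the cusps gives (ii).
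\end{proof}

Write $\X=\X_\KK$ and $C=C_\KK$. Let $\II\subset\OO_\X$ be the ideal of functions vanishing on the boundary of the generic fibre. Then $H^0(\X,\II(k))$ is a lattice in the space $S_k$ of classical cusp forms of weight $k$ and level $\KK$.

Let $\Sigma\subset G^S$ be finite. For $\eta\in\Sigma$, put $\KK_\eta=\KK\cap\eta\KK\eta^{-1}$ and $\X_\eta=\X_{\KK_\eta}$. Let $p_1$ be the projection and $p_2$ the translation by $\eta$. We are in the situation of Section \ref{HeckeSection}. Define
\begin{equation}\label{Trace}
u_\eta(\alpha\otimes f)=\sum_{\kappa\in\KK^S/\KK_\eta^S}\kappa(\alpha\cdot\eta f).
\end{equation}
On functions this is the trace along $p_1$ of $\alpha\cdot p_2^*f$. It preserves integrality because $\X$ is normal, and it preserves vanishing on the boundary. So $\II$ is a Hecke sheaf. The action of $\HH_\Sigma$ on $S_k$ is the usual one, through the map $\HH_\Sigma\to\T_G$, $T_\eta\mapsto[\KK\eta\KK]$.

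We have $p_1^{-1}C=C_{\KK_\eta}=p_2^{-1}C$, so $C$ is stable. Indeed, the corresponding statement for the cusps in the generic fibre is clear, and it passes to specializations by the going-down theorem.

\section{The local cohomology of the cusps}

Put $\Lambda=\OO/p^m$. This section proves the following theorem.

\begin{thm}\label{Injection}
There is an $\HH_\Sigma$-linear injection
\[
H^j_c(X_K,\Lambda)\hookrightarrow H^{j+1}_C(\X,\II/p^m),
\]
where $\HH_\Sigma$ acts on the left through $\mathcal S$.
\end{thm}

Let $R=\widehat\OO_{\X,C}=\B_\KK^{M(\Q)}$, with Jacobson radical $\mm$. We view $R$-modules as quasi-coherent sheaves on $\X$, so that $H^*_C=H^*_\mm$ on them.

Put $\B=\B_\KK/p^m$. By the Iwasawa decomposition, $\B$ is the module of all $\Lambda$-valued functions on the set of pairs
\[
(T,x),\qquad x\in M(\A_f)/K,\quad T\in L_x,\quad T\geq0,
\]
which $M(\Q)$ permutes. Let $\J\subset\B$ be the ideal of series supported on $T>0$. For a subspace $W'\subset F^n$, let $\B_{W'}$ be the quotient obtained by discarding all terms with $T|_{W'}\neq0$. It is a quotient ring, since a sum of semidefinite forms vanishes only if each summand does. The quotient $\B^0=\B_{F^n}$ of constant terms is the module of functions on $M(\A_f)/K$. It is killed by a power of $\mm$.

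Formula \eqref{Trace}, with $\alpha\in\B_{\KK_\eta}^{M(\Q)}$, makes $\B$ a Hecke sheaf on which $M(\Q)$ acts. The ideals just described make sense at every level and are preserved by right translation. So $\J$ and all $\B_{W'}$ are Hecke sheaves too. On $\B^0$, the operator $T_\eta$ acts through $\mathcal S$. By Theorem \ref{Models}, Fourier expansion is a morphism of Hecke sheaves $\II/p^m\to\J^{M(\Q)}$ which identifies the target with the completion of the source. Hence
\begin{equation}\label{Completion}
H^*_C(\X,\II/p^m)=H^*_\mm(\J^{M(\Q)}).
\end{equation}

Let $\PP$ be the set of pairs $w=(W',W)$ of subspaces $W'\subset W\subsetneq F^n$. Order it by
\[
(W',W)\leq(W_1',W_1)\iff W'\subset W_1'\subset W_1\subset W.
\]
Let $\partial\PP$ be the subset where $W'\neq0$; it is closed upwards. For a covariant functor $E$ on $\PP$, let $C^\bullet(E)$ be the complex of simplicial cochains vanishing on $\partial\PP$:
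\[
C^s(E)=\prod_{w_0<\dots<w_s,\ w_0\notin\partial\PP}E(w_s).
\]
If $E$ is $M(\Q)$-equivariant, let $\RR(E)$ be the total complex of group cochains of $M(\Q)$ with values in $C^\bullet(E)$. Both constructions are exact in $E$.

Regard $\B$ as the functor $(W',W)\mapsto\B_{W'}$, and $\B^0$ as a constant functor. Let $\B^+$ be the kernel of the constant term map $\B\to\B^0$. We get an exact sequence of complexes of Hecke sheaves
\begin{equation}\label{SES}
0\to\RR(\B^+)\to\RR(\B)\to\RR(\B^0)\to0.
\end{equation}
The injection will be its connecting map in local cohomology. We first identify the outer terms.

\begin{lem}\label{OuterTerms}\leavevmode
\begin{enumerate}
\item[(i)] The diagonal map $\J^{M(\Q)}\to\RR(\B^+)$ is a quasi-isomorphism.
\item[(ii)] There is a $\T_M$-linear isomorphism $H^j(\RR(\B^0))\cong H^j_c(X_K,\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal Q$ be any set of proper subspaces, ordered by inclusion. The projection $(W',W)\mapsto W'$ is a homotopy equivalence from $\{w\in\PP:W'\in\mathcal Q\}$ to $\mathcal Q$. This follows from Quillen's fibre lemma, \cite[Proposition 1.6]{Quillen}: for $V\in\mathcal Q$, the preimage of $\mathcal Q_{\geq V}$ is contracted by
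\[
(W',W)\geq(V,W)\leq(V,V).
\]

(i) The complex $C^\bullet(\B^+)$ is a product over the pairs $(T,x)$ with $T\neq0$. By the above, the factor at $(T,x)$ computes the cohomology of the poset of subspaces of $\ker T$, relative to the nonzero ones. If $T$ is singular, both posets have a largest element, and the factor is acyclic. If $T>0$, we get $\Lambda$ in degree $0$. So $\J\to C^\bullet(\B^+)$ is a quasi-isomorphism.

The stabilizer in $M(\Q)$ of a pair $(T,x)$ with $T>0$ is finite, hence trivial by neatness. Thus $\J$ is coinduced from the trivial group, and has no higher group cohomology.

(ii) By the first paragraph, $\PP$ is contractible and $\partial\PP$ is equivalent to the Tits building of $F^n$. The homology of the pair is therefore the Steinberg module $\St$, which is free over $\Z$, in degree $n-1$.

Let $\overline{\mathcal D}_M$ be the Borel--Serre bordification of $M(\R)/\R_{>0}K_\infty$. By \cite[\S8]{BS}, the homology of $(\overline{\mathcal D}_M,\partial\overline{\mathcal D}_M)$ is the same $M(\Q)$-module in the same degree. So $C^\bullet(\B^0)$ and the complex of singular cochains of this pair with values in $\B^0$ are both quasi-isomorphic to $\Hom(\St,\B^0)[1-n]$. These quasi-isomorphisms respect $M(\Q)$, and they respect $\T_M$, which acts through $\B^0$.

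The group $M(\Q)$ acts freely and properly on $\overline{\mathcal D}_M\times M(\A_f)/K$, with quotient the Borel--Serre compactification of $X_K$. The group hypercohomology of the singular complex is thus the cohomology of this compactification relative to its boundary, which is $H^*_c(X_K,\Lambda)$.
\end{proof}

Next we allow Laurent series. For $w=(W',W)$ and $x\in M(\A_f)/K$, let $\widetilde B(w,x)$ be the set of series $\sum_{T\in L_x}a_Tq^T$ over $\Lambda$ satisfying two conditions.
\begin{enumerate}
\item[(a)] Every $T$ in the support has $T|_W\geq0$ and $T|_{W'}=0$.
\item[(b)] For each $y\in\Her$ with $y>0$, and each $b\in\R$, only finitely many $T$ in the support have $(T,y)\leq b$.
\end{enumerate}
By (b), this is a ring. Put $\widetilde\B(w)=\prod_x\widetilde B(w,x)$.

For $w\leq w_1$, discarding the terms with $T|_{W_1'}\neq0$ is a ring homomorphism $\widetilde\B(w)\to\widetilde\B(w_1)$, because all exponents are semidefinite on $W_1'\subset W$. This is the reason for using pairs of subspaces. The constant term map now factors through $M(\Q)$-equivariant maps of functors
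\begin{equation}\label{Factor}
\B\to\widetilde\B\to\B^0.
\end{equation}
The first is a map of $R$-algebras. The second is only $\Lambda$-linear.

\begin{lem}\label{UnitIdeal}
The ideal $\mm$ generates the unit ideal of $\widetilde B(w,x)$.
\end{lem}

\begin{proof}
As $(0,W)\leq(W',W)$, we may assume $W'=0$. Write $\widetilde B$ for the ring. Enumerate the positive definite elements $y_1,y_2,\dots$ of $\Her$, and let $v_i(f)$ be the minimum of $(T,y_i)$ on the support of $f$. Then $v_i(ff')\geq v_i(f)+v_i(f')$, and $\widetilde B$ is complete for the topology defined by all the $v_i$.

Since $W\neq F^n$, there is a nonzero $T_0\geq0$ in $L_x$ with $T_0|_W=0$. Thus $q^{-T_0}\in\widetilde B$. Let $O$ be the orbit of $T_0$ under the stabilizer of $x$ in $M(\Q)$. Let $e_k$ be the $k$-th elementary symmetric function of the monomials $q^T$, $T\in O$. For $k\geq1$ it is an invariant series without constant term, so it comes from $\mm$.

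Only finitely many of the numbers $(T-T_0,y_i)$, for $T\in O$, lie below any given bound. So the following product and sum converge, and
\[
\sum_{k\geq0}(-1)^ke_kq^{-kT_0}=\prod_{T\in O}(1-q^{T-T_0})=0,
\]
because the factor at $T=T_0$ vanishes. The partial sums are elements of $1+\mm\widetilde B$ tending to $0$.

It remains to pass from a dense ideal to the unit ideal, which we do by successive approximation, as in \cite{Arens}. Let $f_1,\dots,f_d$ generate $\mm$. Choose partial sums $\epsilon_s=1-\sum_jf_jb_{s,j}$, for $s\geq1$, with $v_i(\epsilon_s)\geq1$ for all $i\leq s$. Put $\pi_0=1$ and $\pi_s=\pi_{s-1}\epsilon_s^{a_s}$. Take $a_s\geq1$ so large that $v_i(\pi_s)\geq s$ and $v_i(\pi_sb_{s+1,j})\geq s$ for all $i\leq s$ and all $j$. Then
\[
c_j=\sum_{s\geq1}\pi_{s-1}b_{s,j}\,(1+\epsilon_s+\dots+\epsilon_s^{a_s-1})
\]
converges, and $\sum_jf_jc_j=\sum_s(\pi_{s-1}-\pi_s)=1$.
\end{proof}

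\begin{proof}[Proof of Theorem \ref{Injection}]
Each term of $\RR(\widetilde\B)$ is a product of rings $\widetilde B(w,x)$. As $\mm$ is finitely generated, it generates the unit ideal in any such product. Hence $H^*_\mm(\RR(\widetilde\B))=0$. It follows that the composite
\[
H^j_\mm(\RR(\B))\to H^j(\RR(\B))\to H^j(\RR(\widetilde\B))
\]
is zero. By \eqref{Factor}, so is the map
\[
H^j_\mm(\RR(\B))\to H^j(\RR(\B^0))=H^j_\mm(\RR(\B^0)).
\]
The connecting map $H^j(\RR(\B^0))\to H^{j+1}_\mm(\RR(\B^+))$ of \eqref{SES} is therefore injective. It is $\HH_\Sigma$-linear by Section \ref{HeckeSection}. Lemma \ref{OuterTerms} and \eqref{Completion} identify its source and target.
\end{proof}

\section{Congruences}

\begin{prop}\label{ChainOnX}
The reduced pullback to $\X$ of the chain in Theorem \ref{HasseThm} is a Hasse chain, and $s_0$ is invertible along $C$.
\end{prop}

\begin{proof}
Let $z$ be a closed point of $\X_\eta$. By flatness it lifts to a point over a finite extension $\OO'$ of $\OO$ whose generic point lies in $Y_{\KK_\eta}$. By properness, the images of this point under $p_1$ and $p_2$ give two $\OO'$-points of $\overline{\mathcal A}$.

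The corresponding semi-abelian schemes are identity components of N\'eron models. So the prime-to-$p$ quasi-isogeny between their generic fibres extends. It gives an isomorphism of formal groups, inducing the given isomorphism on $\omega$. Theorem \ref{HasseThm}(i) now gives stability and invariance at $z$.

Over a zero-dimensional cusp the semi-abelian variety is a torus, so Theorem \ref{HasseThm}(ii) gives the last claim.
\end{proof}

Let $\fa_{\Sigma,b}\subset\HH_\Sigma$ be the ideals \eqref{Ideals}, defined by the cusp forms of weights $n<k\leq b$.

\begin{definition}
A $\T_G$-module is $N$-classical if, for each finite $\Sigma\subset G^S$, it is killed by $\fa_{\Sigma,b}^N$ for large $b$.
\end{definition}

This property depends only on the annihilator. It passes to subquotients and to sums of copies of a module. The constants $N$ add in extensions.

\begin{thm}\label{Classical}
The $\T_G$-module $H^j_c(X_K,\Z/p^m)$, with the action through $\mathcal S$, is $(2^r-1)$-classical.
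\end{thm}

\begin{proof}
We may replace $\Z/p^m$ by $\Lambda$. Fix $\Sigma$. By Theorem \ref{Injection}, the module embeds into $H^{j+1}_C(\X,\II/p^m)$, and it has finite length over $\Lambda$. Lemma \ref{Lift} lifts a power of $s_0$ to a section $t$ on $\X_\Lambda$ acting by morphisms of Hecke sheaves. Lemma \ref{LocalGlobal} then gives an $\HH_\Sigma$-linear embedding into $H^{j+1}(\X,\II(-k)/p^m)$ for some $k$. Apply Proposition \ref{Devissage}.
\end{proof}

\chapter{Galois representations}\label{GaloisChapter}

Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified at the finite places outside $S$. For $v\notin S$, let $\Frob_v$ be a geometric Frobenius and $q_v$ the size of the residue field. The Hecke polynomial is
\[
P_v(X)=\prod_{i=1}^n\bigl(1-q_v^{(n+1)/2}\alpha_iX\bigr)\in\T_M[X],
\]
where the $\alpha_i$ are the universal Satake parameters at $v$. This is the normalization of \cite{Scholze}. Its leading coefficient is a unit. Let $P_v^\vee$ be the polynomial with constant term $1$ and inverse roots. Put $e=1$ if $F$ is totally real and $e=0$ if $F$ is CM.

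\section{Recollections}\label{Recollections}

Keep the notation of Chapter \ref{CuspChapter}. Define
\[
\widetilde P_v(X)=\prod_\beta\bigl(1-q_v^{(1-e)/2}\beta X\bigr),
\]
where $\beta$ runs through the universal Satake parameters at $v$ of the standard transfer from $G$ to $\GL_{2n+e}/F$. By the Satake isomorphism, the coefficients of these polynomials lie in $\T_G$ and generate it.

The modulus character of $P$ is $|\det|^{n+e}$. So $\mathcal S$ sends the parameters $\beta$ to the $q_v^{(n+e)/2}\alpha_i$ at $v$, the inverses of the same quantities at $v^c$, and $1$ if $e=1$. In other words,
\begin{equation}\label{Satake}
\mathcal S(\widetilde P_v)(X)=P_v(X)\,P_{v^c}^\vee(q_v^{1-e}X)\,(1-X)^e.
\end{equation}

\begin{thm}\label{CharZero}
Let $k>n$, and let $\theta$ be an eigensystem of $\T_G$ on $S_k$. There is a continuous representation $G_{F,S}\to\GL_{2n+e}(\overline\Q_p)$ in which $\Frob_v$ has characteristic polynomial $\theta(\widetilde P_v)$ for all $v\notin S$.
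\end{thm}

\begin{proof}
The eigensystem comes from a cuspidal representation of $G$ which at infinity is the holomorphic discrete series of scalar weight $k$. By \cite[Theorem 1.5.2]{Arthur}, respectively \cite[Theorem 2.5.2]{Mok}, its standard transfer is an isobaric sum of conjugate self-dual cuspidal representations twisted by powers of $|\det|^{1/2}$. At each infinite place the transfer has infinitesimal character
\[
\{0,\pm(k-1),\dots,\pm(k-n)\},\quad\text{respectively}\quad\{\pm(k-\tfrac12),\dots,\pm(k-n+\tfrac12)\}.
\]
After twisting by $|\det|^{(e-1)/2}$, every summand has regular integral infinitesimal character. It therefore has a Galois representation matching its Satake parameters, by \cite[Theorems 1.1, 1.2]{BLGHT}. Take the direct sum.
\end{proof}

This is our only use of \cite{Arthur} and \cite{Mok}; for recent work on the hypotheses of those books, see \cite{AGIKMS} and \cite{HD}. Suppose that $F$ contains an imaginary quadratic field, and that $S$ is the preimage of a set of rational primes containing those ramified in $F$. Then the theorem follows instead from Shin's base change, in the form \cite[Theorem 2.3.3]{ACC}. So we also recover the unconditional case of \cite{Scholze}.

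Let $\T_b$ be the image of $\T_G$ in $\End(\bigoplus_{n<k\leq b}S_k)$, and put $\widehat\T=\varprojlim_b\T_b/p^b$.

\begin{lem}\label{BigHecke}
There is a continuous $(2n+e)$-dimensional determinant of $G_{F,S}$ over $\widehat\T$ with Frobenius polynomials $\widetilde P_v$. There is a finite set $\Sigma_0$ such that $\HH_{\Sigma_0}$ surjects onto every $\T_b$.
\end{lem}

\begin{proof}
Discrete series are cohomological, and cuspidal cohomology injects into singular cohomology, \cite{Borel}. So each eigensystem on $S_k$, for $k>n$, occurs in $H^*(Y_\KK,\mathcal V)[1/p]$. Here $\mathcal V$ comes from a $\KK_p$-stable lattice in an algebraic representation over a finite extension of $\Q_p$. The Petersson product shows that $\T_G$ acts semisimply on $S_k$. Hence $\T_b$ is reduced and finite flat over $\Z_p$.

Theorem \ref{CharZero} gives a determinant over a finite product of copies of $\overline\Q_p$ containing $\T_b$. By Chebotarev's theorem and Section \ref{DetSection}, it descends to $\T_b$, compatibly in $b$. This proves the first claim.

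Since $\KK_p$ is pro-$p$, the reduction of $\mathcal V$ is a successive extension of constant sheaves. So every maximal ideal of every $\T_b$ occurs in the finite group $H^*(Y_\KK,\F_p)$. Thus $\widehat\T$ is a finite product of profinite local rings.

Each factor is topologically generated by the coefficients of the determinant. It is therefore a quotient of the universal deformation ring of its residual determinant, which is noetherian by \cite[Proposition E]{Chenevier}. Let $\mathfrak r$ be the Jacobson radical of $\widehat\T$, and choose $\Sigma_0$ such that $\HH_{\Sigma_0}$ surjects onto the finite ring $\widehat\T/\mathfrak r^2$. Then $\HH_{\Sigma_0}$ has dense image in $\widehat\T$, and it surjects onto each $\T_b$ by Nakayama's lemma.
\end{proof}

\begin{prop}\label{BigDet}
Let $A$ be a finite commutative $\Z_p$-algebra with a faithful module $H$. Let $\phi:\T_G\to A$ be a homomorphism making $H$ an $N$-classical module. Then there are an ideal $I\subset A$ with $I^N=0$ and a continuous $(2n+e)$-dimensional determinant of $G_{F,S}$ over $A/I$ with Frobenius polynomials $\phi(\widetilde P_v)$.
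\end{prop}

\begin{proof}
The ideals $\phi(\fa_{\Sigma,b})A$ decrease with $b$, so they stabilize at an ideal $I_\Sigma$, and $I_\Sigma^N=0$. The $I_\Sigma$ increase with $\Sigma$, so they stabilize at an ideal $I$ with $I^N=0$.

For $\Sigma\supset\Sigma_0$ we have $\HH_\Sigma/\fa_{\Sigma,b}=\T_b/p^b$. Hence there is a continuous map $\widehat\T\to A/I$ agreeing with $\phi$ on $\HH_\Sigma$. These maps coincide on the dense image of $\HH_{\Sigma_0}$, so they are all equal. The common map extends $\phi$ modulo $I$. Apply it to the determinant of Lemma \ref{BigHecke}.
\end{proof}

\section{Separating the factors}

We no longer assume that $S$ contains an auxiliary prime. For an odd prime $\ell\neq p$, put $S_\ell=S\cup\{v\mid\ell\}$. By an \emph{$\ell$-character} we mean a continuous character $\chi$ of $\Z_\ell^\times$ of finite $\ell$-power order. We also regard it as a Galois character through the cyclotomic character, and write $\chi(v)=\chi(\Frob_v)=\chi(q_v^{-1})$. Let $\Z[\chi]$ be the ring generated by its values.

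\begin{prop}\label{Separate}
Let $A$ be a finite commutative $\Z_p$-algebra. For $v\notin S$, let $P_v,Q_v\in A[X]$ have degree $n$, constant term $1$ and invertible leading coefficient. Suppose that for every odd prime $\ell\neq p$ and every $\ell$-character $\chi$ there are an ideal $I_\chi\subset A\otimes\Z[\chi]$ with $I_\chi^N=0$ and a continuous $(2n+e)$-dimensional determinant $D_\chi$ of $G_{F,S_\ell}$ over the quotient, such that
\[
D_\chi(1-X\Frob_v)=P_v(\chi(v)X)\,Q_v(\chi(v)^{-1}X)\,(1-X)^e\qquad(v\notin S_\ell).
\]
Then there are an ideal $I\subset A$ with $I^N=0$ and a continuous $n$-dimensional determinant of $G_{F,S}$ over $A/I$ with Frobenius polynomials $P_v$ for all $v\notin S$.
\end{prop}

\begin{proof}
\emph{Step 1: $P_v$ and $Q_v$ depend continuously on $\Frob_v$.}
There are only finitely many distinct $P_v$ and $Q_v$. Their roots at the geometric points of $\Spec A$ are thus roots of unity of order dividing a fixed integer $b$. Consider primes $\ell\nmid2pb$ that are unramified in $F$ and lie below no place of $S$.

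For each such $\ell$, choose a nontrivial $\ell$-character $\chi_\ell$ with $\chi_\ell(q)\neq1$ for all integers $1<q<\ell$. This is possible because these $q$ have infinite order in $\Z_\ell^\times$. As $A$ is finite, there is an infinite set $\mathcal L$ of these primes on which $J=I_{\chi_\ell}\cap A$ is constant.

Fix $\ell\in\mathcal L$. Suppose $v,v'\notin S_\ell$ have $\chi_\ell(v)=\chi_\ell(v')=z\neq1$, and the same characteristic polynomial under $D_{\chi_\ell}$. Then
\[
P_v(zX)Q_v(z^{-1}X)\equiv P_{v'}(zX)Q_{v'}(z^{-1}X)\pmod{I_{\chi_\ell}}.
\]
At every geometric point, $z^2$ has order a nontrivial power of $\ell$. So each $P$-factor here is coprime to each $Q$-factor. Hence $P_v(zX)$ and $P_{v'}(zX)$ divide each other, and are equal. It follows that $(P_v,Q_v)\equiv(P_{v'},Q_{v'})$ modulo $J$.

Let $N_\ell$ be the kernel of $\Gal(\overline F/F)\to G_{F,S_\ell}$, and let $U_\ell\subset\Gal(\overline F/F)$ be the open and closed set where $\chi_\ell\neq1$. By Chebotarev's theorem, there is a unique locally constant $N_\ell$-invariant function $\Phi_\ell$ on $U_\ell$ whose value at Frobenius elements is $(P_v,Q_v)$ modulo $J$. By density, these functions agree on overlaps.

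For $\ell\neq\ell'$, the product $N_\ell N_{\ell'}$ is the kernel of the map to $G_{F,S}$. So if $\sigma\in U_\ell$ and $\sigma'\in U_{\ell'}$ have the same image in $G_{F,S}$, the cosets $\sigma N_\ell$ and $\sigma'N_{\ell'}$ meet, and $\Phi_\ell(\sigma)=\Phi_{\ell'}(\sigma')$. Each $U_\ell$ surjects onto $G_{F,S}$, because inertia above $\ell$ surjects onto the image of $\chi_\ell$.

All the $\Phi_\ell$ therefore come from a single locally constant function $\sigma\mapsto(P_\sigma,Q_\sigma)$ on $G_{F,S}$. It factors through a finite quotient $\Delta$. Taking $\ell>q_v$ shows that its value at $\Frob_v$ is $(P_v,Q_v)$ modulo $J$, for every $v\notin S$.

\emph{Step 2: the twist becomes a variable.}
Let $\zeta_\ell$ generate the image of $\chi_\ell$. By the same fact about inertia, $\sigma\mapsto(\sigma,\chi_\ell(\sigma)^{-1})$ maps $G_{F,S_\ell}$ onto $\Delta\times\langle\zeta_\ell\rangle$. The twist of $D_{\chi_\ell}$ by $\chi_\ell^{-1}$ descends to this quotient. Pull it back to the monoid $\Delta\times\Z_{\geq0}$ along $k\mapsto\zeta_\ell^k$. The characteristic polynomial of $(\sigma,k)$ is then the value at $Y=\zeta_\ell$ of
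\begin{equation}\label{Universal}
P_\sigma(X)\,Q_\sigma(Y^{2k}X)\,(1-Y^kX)^e.
\end{equation}

Let $\widetilde I$ be the kernel of the evaluation map
\[
A[Y]\to\prod_{\ell\in\mathcal L}(A\otimes\Z[\zeta_\ell])/I_{\chi_\ell}.
\]
It contains $J$. The map to $\prod_\ell A\otimes\Z[\zeta_\ell]$ is injective, since the degrees of the $\zeta_\ell$ are unbounded. So $\widetilde I^N=0$. By Section \ref{DetSection}, the product of our determinants descends to $A[Y]/\widetilde I$, with characteristic polynomials \eqref{Universal}.

\emph{Step 3: set $Y=0$.}
Put $I=\{f(0):f\in\widetilde I\}$, so that $I^N=0$. We obtain a determinant $D_0$ of $\Delta\times\Z_{\geq0}$ over $A/I$ in which $(\sigma,k)$ has characteristic polynomial $P_\sigma$ for every $k\geq1$. It descends to the monoid $\Delta\times\{1,\epsilon\}$, where $\epsilon=\epsilon^2$ is the common image of all $k\geq1$. Define
\[
D(x)=D_0(1-\epsilon+\epsilon x).
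\]
As $\epsilon$ is a central idempotent, $D$ is a multiplicative polynomial law on $(A/I)[\Delta]$. It satisfies $D(1-X\sigma)=D_0(1-X\epsilon\sigma)=P_\sigma(X)$.

On scalars $t$, the polynomial $D(t)=P_1(1-t)$ has degree $n$ and invertible leading coefficient. Comparing coefficients of $s^n$ in $D(st)=D(s)D(t)$ gives $D(t)=t^n$. So $D$ is homogeneous of degree $n$.
\end{proof}

\section{Conclusion}

Let $F$ be totally real or CM. Let $S$ be a finite set of finite places, stable under $c$, containing those above $p$ and those ramified over $F^+$. Let $K=K_SK^S\subset\GL_n(\widehat\OO_F)$ be any open subgroup with $K^S=\prod_{v\notin S}\GL_n(\OO_{F_v})$. If $K$ is not neat, regard $X_K$ as a stack.

Let $\xi$ be an algebraic representation of $\Res_{\OO_F/\Z}\GL_n$ on a finite free $\overline\Z_p$-module, and $\mathcal M_\xi$ the associated local system on $X_K$. As before, $\T_M$ is the Hecke algebra away from $S$.

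\begin{thm}\label{MainThm}
There is an integer $N$, depending only on $n$ and $[F:\Q]$, with the following property. For any such $S$, $K$, $\xi$ and any $i,m\geq0$, let $A$ be the image of $\T_M$ in $\End(H^i(X_K,\mathcal M_\xi/p^m))$. Then there are an ideal $I\subset A$ with $I^N=0$ and a continuous $n$-dimensional determinant $D$ of $G_{F,S}$ over $A/I$ such that
\[
D(1-X\Frob_v)=P_v(X)\qquad\text{for all }v\notin S.
\]
\end{thm}

\begin{proof}
Take $N=n^2[F:\Q](2^r-1)$, with $r$ as in Theorem \ref{HasseThm} for $g=n[F:\Q]$. Put $H=H^i(X_K,\mathcal M_\xi/p^m)$. The ring $A$ is finite, because $\xi$ is defined over a finite extension of $\Z_p$. We verify the hypothesis of Proposition \ref{Separate}.

Fix $\ell$ and an $\ell$-character $\chi$. We apply Chapter \ref{CuspChapter} to the set $S_\ell$, and use only Hecke operators away from $S_\ell$. Choose $\mathfrak n$ supported below $S_\ell$ and divisible by $p\ell$, by $p^m$ and by the conductor of $\chi$. Take it so divisible that $K'=K(\mathfrak n)$ lies in $K$ and acts trivially on $\xi$ modulo $p^m$.

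Let $\nu=N_{F/\Q}\circ\det$. For $l\in\{p,\ell\}$, define
\[
\lambda_l:M(\A_f)\to\Z_l^\times,\qquad\lambda_l(x)=\nu(x)_l\,|\nu(x)|_{\A_f}.
\]
This character is the sign of $\nu$ on $M(\Q)$, and is $|\det|$ away from $S_\ell$.

The orientation character of $M(\Q)$ on its symmetric space is $\operatorname{sign}(\nu)^{n+1}$. So $\lambda_p^{n+1}$ trivializes the orientation sheaf of $X_{K'}$ modulo $p^m$. Poincar\'e duality then makes $H^j(X_{K'},\Z/p^m)$ dual to $H_c^{\dim X_K-j}(X_{K'},\Z/p^m)$, with adjunction given by the involution
\[
\iota[K'xK']=|\det x|^{n+1}[K'x^{-1}K'].
\]
It exchanges $P_v$ and $P_v^\vee$. By Theorem \ref{Classical}, $H^j(X_{K'},\Z/p^m)$ is $(2^r-1)$-classical for the action through $\iota\mathcal S$.

As $\chi$ has odd order, $\chi\circ\lambda_\ell$ is a locally constant function on $X_{K'}$. On $H^j(X_{K'},\Z/p^m)\otimes\Z[\chi]$, multiplication by this function intertwines the Hecke action with its twist by
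\[
\mathrm{tw}_\chi[K'xK']=\chi(|\det x|)[K'xK'].
\]
So this module is also $(2^r-1)$-classical for the action through $\phi=\mathrm{tw}_\chi\circ\iota\circ\mathcal S$.

Now use the Hochschild--Serre spectral sequence
\[
H^a(K/K',H^j(X_{K'},\mathcal M_\xi/p^m))\Rightarrow H^{a+j}(X_K,\mathcal M_\xi/p^m).
\]
As a Hecke module, each term is a subquotient of a sum of copies of $H^j(X_{K'},\Z/p^m)$. It vanishes unless $0\leq j<n^2[F:\Q]$. Hence $H\otimes\Z[\chi]$ is $N$-classical for the action through $\phi$.

Proposition \ref{BigDet} gives a determinant of $G_{F,S_\ell}$ over $(A\otimes\Z[\chi])/I_\chi$, with $I_\chi^N=0$. By \eqref{Satake}, its Frobenius polynomials are
\[
P_v^\vee(\chi(v)^{-1}X)\,P_{v^c}(q_v^{1-e}\chi(v)X)\,(1-X)^e.
\]
Its dual, obtained by composing with $\sigma\mapsto\sigma^{-1}$, satisfies the hypothesis of Proposition \ref{Separate} with $Q_v(X)=P_{v^c}^\vee(q_v^{e-1}X)$. That proposition finishes the proof.
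\end{proof}

As in \cite{Scholze}, one obtains actual representations over fields. In particular, Conjecture \ref{ConjAsh} holds for $F$.

\begin{cor}
Let $k$ be $\overline\F_p$ or $\overline\Q_p$, and let $\theta:\T_M\to k$ be an eigensystem in $H^i(X_K,\mathcal M_\xi\otimes k)$. There is a continuous semisimple representation $\rho:G_{F,S}\to\GL_n(k)$ with $\det(1-X\rho(\Frob_v))=\theta(P_v)$ for all $v\notin S$.
\end{cor}

\begin{proof}
A continuous determinant over $k$ comes from a semisimple representation, by \cite[Theorem 2.12]{Chenevier}, and this representation is continuous. For $k=\overline\F_p$, take $m=1$ in the theorem.

For $k=\overline\Q_p$, work over a finite extension $\OO'$ of $\Z_p$ over which $\xi$ and $\theta$ are defined. Then $H^i(X_K,\mathcal M_\xi)$ has a free quotient of rank one on which $\T_M$ acts by $\theta$. As $H^i(X_K,\mathcal M_\xi)/p^m$ embeds into $H^i(X_K,\mathcal M_\xi/p^m)$, the character $\theta$ modulo $p^m$ factors through $A$. It sends $I$ into $p^{\lfloor m/N\rfloor}\OO'/p^m$. The resulting determinants over $\OO'/p^{\lfloor m/N\rfloor}$ are compatible by Chebotarev's theorem. Take their limit.
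\end{proof}

Regular algebraic cuspidal representations of $\GL_n(\A_F)$ contribute to these cohomology groups after a character twist, \cite[Lemme 3.14]{Clozel}. So the corollary also gives their Galois representations, first constructed in \cite{HLTT}.

\begin{thebibliography}{99}

\bibitem{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).

\bibitem{Arens} R.~Arens, \emph{Dense inverse limit rings}, Michigan Math. J. 5 (1958).

\bibitem{Arthur} J.~Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.

\bibitem{Ash} A.~Ash, \emph{Galois representations attached to mod $p$ cohomology of $\GL(n,\Z)$}, Duke Math. J. 65 (1992).

\bibitem{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint, 2024.

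\bibitem{BLGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris and R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).

\bibitem{BBM} P.~Berthelot, L.~Breen and W.~Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, 1982.

\bibitem{BhattScholze} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem{Borel} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14, 1981.

\bibitem{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).

\bibitem{Boxer} G.~Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard, 2015, arXiv:1507.05922.

\bibitem{CS} A.~Caraiani and S.~W.~Shin, \emph{Recent progress on Langlands reciprocity for $\GL_n$: Shimura varieties and beyond}, arXiv:2311.13382.

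\bibitem{Chenevier} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations 1, LMS Lecture Note Ser. 414, 2014.

\bibitem{Clozel} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem{ERX} M.~Emerton, D.~Reduzzi and L.~Xiao, \emph{Galois representations and torsion in the coherent cohomology of Hilbert modular varieties}, J. reine angew. Math. 726 (2017).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Freitag} E.~Freitag, \emph{Lokale und globale Invarianten der Hilbertschen Modulgruppe}, Invent. Math. 17 (1972).

\bibitem{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).

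\bibitem{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem{HLTT} M.~Harris, K.-W.~Lan, R.~Taylor and J.~Thorne, \emph{On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).

\bibitem{HZ} M.~Harris and S.~Zucker, \emph{Boundary cohomology of Shimura varieties I}, Ann. Sci. \'Ec. Norm. Sup\'er. 27 (1994).

\bibitem{RD} R.~Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. 20, 1966.

\bibitem{LanComp} K.-W.~Lan, \emph{Comparison between analytic and algebraic constructions of toroidal compactifications of PEL-type Shimura varieties}, J. reine angew. Math. 664 (2012).

\bibitem{Lan} K.-W.~Lan, \emph{Compactifications of PEL-type Shimura varieties in ramified characteristics}, Forum Math. Sigma 4 (2016).

\bibitem{MP} K.~Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

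\bibitem{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem{NT} J.~Newton and J.~Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).

\bibitem{Oort} F.~Oort, \emph{A stratification of a moduli space of abelian varieties}, in Moduli of abelian varieties, Progr. Math. 195, 2001.

\bibitem{Quillen} D.~Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978).

\bibitem{Scholze} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015); numbering as in arXiv:1306.2070.

\bibitem{Serre} J.-P.~Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).

\end{thebibliography}
\end{document}
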